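# A shattering theorem for sparsification, with optimal sparsifiers for norms, codes and groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize how well sums of arbitrary nonnegative functions can be sparsified. The only obstruction is a box in a coordinate projection of the convex cone that the functions generate. For bounds polynomial in $1/\varepsilon$, the characterization loses only a constant factor. We deduce sparsifiers with $O(n/\varepsilon^2)$ terms for all sums of seminorms on $\mathbb R^n$, hypergraph cuts, linear codes over any field, and $\ell_p$ row sampling with $0<p\le2$. Every weighted Cayley graph of every finite group $G$ has a spectral sparsifier with $O(\log|G|/\varepsilon^2)$ generators. These bounds are optimal. We also prove that $\ell_p$ row sampling for $p>2$ needs $\Omega_p(n^{p/2}/\varepsilon^2)$ rows when $\varepsilon\ge n^{-1/2}$.

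## 1. Introduction

Let $f_1,\dots,f_m:X\to[0,\infty)$ be functions on any set, and write $F_w=\sum_i w_if_i$. For $0<\varepsilon<1$, an *$\varepsilon$-sparsifier* of a vector $w\ge0$ is a vector $w'\ge0$, supported within the support of $w$, such that
$$|F_{w'}(x)-F_w(x)|\le\varepsilon F_w(x)\qquad\text{for all }x\in X.$$
Let $\mathrm{sp}(\varepsilon)$ be the least $k$ such that every $w\ge0$ has an $\varepsilon$-sparsifier with at most $k$ nonzero entries.

Row sampling for $\ell_p$ subspace embeddings is the case $f_i(x)=|\langle a_i,x\rangle|^p$ on $\mathbb R^n$. Lewis weight sampling gives $n^{\max(1,p/2)}/\varepsilon^2$ rows, up to logarithms. Woodruff and Yasuda [WY] asked for the optimal bound, and asked whether $n^{p/2}/\varepsilon^2$ rows are necessary for $p>2$.

Such logarithms occur throughout sparsification, because independent sampling cannot avoid them. Starting with Batson, Spielman and Srivastava [BSS], they have been removed for several particular families of functions. We give a criterion that applies to every family.

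### The main theorem

For $K\subseteq\mathbb R^m$ and $S\subseteq[m]$, let $K_S$ denote the coordinate projection of $K$ onto $\mathbb R^S$. Let $\mathcal M$ be the cone of finite nonnegative combinations of the vectors $(f_1(x),\dots,f_m(x))$, $x\in X$.

**Definition.** For $0<t<1$, a set $S\subseteq[m]$ is *$t$-shattered* if there are numbers $b_i>0$ with
$$\prod_{i\in S}\,[(1-t)b_i,\,(1+t)b_i]\subseteq\mathcal M_S .$$
Let $D(t)$ be the largest size of a $t$-shattered set. For real $k>0$, put $\beta(k)=\sup\{t:D(t)\ge k\}$, with $\sup\emptyset=0$.

Both $D$ and $\beta$ are nonincreasing. Neither changes when the $f_i$ are multiplied by positive constants.

**Theorem 1.** *For every family of nonnegative functions:*

1. *$\mathrm{sp}(\varepsilon)\ge\frac12D(2\varepsilon)$ for $\varepsilon<1/2$.*
2. *If $k\ge1$ and $\sum_{j\ge0}\beta(2^jk)\le10^{-7}\varepsilon$, then $\mathrm{sp}(\varepsilon)\le40k$.*
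3. *Let $\alpha>0$ and $A\ge1$. If $D(t)\le At^{-\alpha}$ for all $t$, then $\mathrm{sp}(\varepsilon)\le C_\alpha A\varepsilon^{-\alpha}$ for all $\varepsilon$. Conversely, if $\mathrm{sp}(\varepsilon)\le A\varepsilon^{-\alpha}$ for all $\varepsilon$, then $D(t)\le2^{1+\alpha}At^{-\alpha}$ for all $t$.*

### Applications

The *chain length* of a family of $\{0,1\}$-valued functions is the largest $\ell$ for which there are indices $i_1,\dots,i_\ell$ and points $x_1,\dots,x_\ell$ with $f_{i_a}(x_a)=1$, and $f_{i_c}(x_a)=0$ whenever $c>a$.

**Theorem 2.** *There is an absolute constant $C$ such that $\mathrm{sp}(\varepsilon)\le Cd/\varepsilon^2$ in each of the following cases.*

- **(a) Set systems.** *The $f_i$ are $\{0,1\}$-valued, and $d$ is their chain length.*
- **(b) Row sampling.** *$f_i(x)=|\langle a_i,x\rangle|^p$ on $\mathbb R^n$ with $0<p\le2$, and $d=n$.*
- **(c) Norms.** *The $f_i$ are arbitrary seminorms on $\mathbb R^n$, and $d=n$.*
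- **(d) Cayley graphs.** *$G$ is a finite group, $f_g(x)=\frac12\sum_{u\in G}(x_u-x_{gu})^2$ for $g\in G$ and $x\in\mathbb R^G$, and $d=\log|G|$.*

Each case contains cut sparsification of $n$-vertex graphs. For (d), take $G=\mathbb F_2^n$ with generators $e_u+e_v$. Hence all four bounds are optimal for $\varepsilon\gtrsim d^{-1/2}$, by the lower bound in [ACK+].

Chain length is a lower bound on $\mathrm{sp}(\varepsilon)$ for every set system [BG]. So for fixed $\varepsilon$, case (a) determines the weighted sparsifier size of every constraint satisfaction problem up to a constant factor. Some specific consequences are:

- **Hypergraphs.** Every weighted hypergraph on $n$ vertices has a sparsifier with $O(n/\varepsilon^2)$ hyperedges that preserves all cuts, including multiway cuts. Indeed, along a chain the common refinement of the partitions $x_1,\dots,x_a$ becomes strictly finer, so $d\le n-1$.
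- **Codes and matroids.** The Hamming weights of a linear code of dimension $n$ over any field are preserved by $O(n/\varepsilon^2)$ coordinates, since the codewords of a chain are independent. The same bound holds for complements of flats in a matroid of rank $n$.
- **Submodular functions.** A sum of symmetric, or of monotone, submodular functions on $n$ elements that vanish at $\emptyset$ has a sparsifier with $O(n/\varepsilon^2)$ terms. Apply (c) to the Lovász extensions, evaluated at $|x|$ in the monotone case.

Our last result answers the lower bound question of [WY].

**Theorem 3.** *For every $p\ge2$ there is $c_p>0$ with the following property. If $n^{-1/2}\le\varepsilon\le1/30$, there are vectors $a_i\in\mathbb R^n$ such that every $\varepsilon$-sparsifier of $\sum_i|\langle a_i,x\rangle|^p$ has at least $c_pn^{p/2}/\varepsilon^2$ terms.*

This matches the upper bound of [WY] up to logarithms, and that of [Sch] for even $p$ up to constants. It also shows that the exponent $2$ in the bound $O_{p,\eta}(n^{p/2}\varepsilon^{-2-\eta})$ of [PT], valid for all $\eta>0$, cannot be lowered. Some restriction on $\varepsilon$ is necessary, since for even $p$ an exact sparsifier with at most $n^p$ terms exists.

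### Previous results

The table lists the best earlier bounds known to us. Here $\tilde O$ and $\tilde\Omega$ hide logarithmic factors.

| Problem | Previously | Here |
|---|---|---|
| Sums of seminorms | $\tilde O(n/\varepsilon^2)$ [JLLS] | $O(n/\varepsilon^2)$ |
| Hypergraph cuts | $O(n\log n/\varepsilon^2)$ [CKN] | $O(n/\varepsilon^2)$ |
| Linear codes, matroids | $\tilde O(n/\varepsilon^2)$ [KPS, Q]; $O(n/\varepsilon^2)$ for binary codes [BKMT] | $O(n/\varepsilon^2)$ |
| Set systems of chain length $d$ | $\tilde O(d/\varepsilon^2)$ [BG] | $O(d/\varepsilon^2)$ |
| Cayley graphs on $N$ vertices | $\mathrm{polylog}(N)/\varepsilon^2$ [HLMPZ]; optimal for abelian groups [BKMT] | $O(\log N/\varepsilon^2)$ |
| $\ell_p$, $0<p<1$ | $O_p(n\varepsilon^{-2/p}\log^{1/p}(2/\varepsilon))$ [DK], or $\tilde O(n/\varepsilon^2)$ | $O(n/\varepsilon^2)$ |
| $\ell_p$, $p>2$, lower bound | $\tilde\Omega(n^{p/2}/\varepsilon+n/\varepsilon^2)$; see [LMW, §1.4] | $\Omega_p(n^{p/2}/\varepsilon^2)$ |

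Case (b) was known for $p=2$ [BSS] and for $p=1$ [RR26]. Dai and Kosov proved it for $1<p<2$ with constant $O((p-1)^{-2})$; see [DK, §1]. Our proof does not use these results.

### Method and credit

We reduce the support by repeated partial coloring, as Reis and Rothvoss do [RR20, RR26]. We find each coloring by maximizing a random linear function, as Eldan and Singh do [ES]. The new step is to examine the dual solutions. If the coloring usually fails, these solutions exhibit a large shattered set.

Finding cubes in coordinate projections by the Sauer–Shelah lemma is classical; see [RV]. Lemma 5 uses a convolution argument in the style of Rogers and Shephard [RS]. Section 4.3 extends the Minkowski subtraction idea of [RR26] from segments to arbitrary symmetric bodies.

## 2. Two lemmas on cubes

**Lemma 4.** *Let $K\subseteq\mathbb R^r$ be convex, $z\in\mathbb R^r$ and $h>0$. Say that $v$ realizes $\sigma\in\{\pm1\}^r$ at $i$ if $\sigma_i(v_i-z_i)\ge h$.*

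*(i) Suppose that more than $2^re^{-r/8}$ sign vectors are each realized at every coordinate by a point of $K$. Then $K_S\supseteq z_S+[-h,h]^S$ for some $S$ with $|S|>r/4$.*

*(ii) Suppose that $r\ge11$, and that at least half of all sign vectors are each realized by a point of $K$ outside at most $r/100$ coordinates. Then the same inclusion holds for some $S$ with $|S|\ge r/5$.*

*Proof.* (i) Hoeffding's inequality gives $\sum_{j\le r/4}\binom rj\le2^re^{-r/8}$. By the Sauer–Shelah lemma, there is a set $S$ with $|S|>r/4$ on which the realized vectors take every sign pattern. Choose one realizing point of $K_S$ for each pattern. For any $\theta\in\mathbb R^S$, the point $v$ chosen for the signs of $\theta$ satisfies $\langle\theta,v-z_S\rangle\ge h\|\theta\|_1$. By separation, the convex hull of the chosen points contains $z_S+[-h,h]^S$.

(ii) By the entropy bound, there are at most $e^{0.06r}$ sets of size at most $r/100$. So one exceptional set is shared by at least $2^{r-1}e^{-0.06r}$ sign vectors. Let $I$ be its complement, so that $|I|\ge0.99r$. These vectors have at least
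$$2^{|I|-1}e^{-0.06r}>2^{|I|}e^{-|I|/8}$$
distinct restrictions to $I$, where the inequality uses $r\ge11$. Apply (i) to $K_I$. ∎

The next lemma passes from a cube in $K-K$ to a cube in a projection of $K$, losing only constants.

**Lemma 5.** *Let $K\subseteq\mathbb R^r$ be compact and convex, with $K-K\supseteq[-1,1]^r$. Then $K_S$ contains a translate of $[-\frac1{400},\frac1{400}]^S$ for some $S$ with $|S|>r/4$.*

*Proof.* The hypothesis implies $\operatorname{vol}K>0$. Put $\theta=1/20$ and $h=\theta^2$, and define
$$\rho(x)=\operatorname{vol}\{y\in K:x+\theta y\in K\}.$$
By Fubini's theorem, $\int\rho=(\operatorname{vol}K)^2$. Consider the set
$$L=(1-\theta+\theta^2)K-\theta^2K=(1-\theta)K+\theta^2(K-K).$$

Let $x=(1-\theta+\theta^2)a-\theta^2b\in L$, with $a,b\in K$. For any $c\in K$, the point $y=\theta b+(1-\theta)c$ lies in $K$, and
$$x+\theta y=(1-\theta+\theta^2)a+(\theta-\theta^2)c\in K.$$
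Thus $\rho\ge(1-\theta)^r\operatorname{vol}K$ on $L$, and so $\operatorname{vol}L\le(1-\theta)^{-r}\operatorname{vol}K$.

Put $K'=K+[-h,h]^r$. Since $L\supseteq(1-\theta)K'$, we obtain
$$\operatorname{vol}K'\le(1-\theta)^{-2r}\operatorname{vol}K<e^{r/8}\operatorname{vol}K.$$
Choose $z$ uniformly in $K'$. For each sign vector $\sigma$ we have $K-h\sigma\subseteq K'$, so $z+h\sigma\in K$ with probability greater than $e^{-r/8}$. Hence, for some $z$, more than $2^re^{-r/8}$ of the points $z+h\sigma$ lie in $K$. Apply Lemma 4(i). ∎

## 3. Proof of Theorem 1

**Lemma 6.** *Let $w\ge0$ have support of size $r\ge11$, and suppose $2\cdot10^4\,\beta(r/40)<\delta<1$. Then $w$ has a $\delta$-sparsifier with at most $199r/200$ nonzero entries.*

*Proof.* Discard the indices outside the support and absorb the weights into the functions. We may then assume $m=r$ and $w=\mathbf 1$. Define
$$T=\Big\{v\in\overline{\mathcal M}:\sum_iv_i\le r/\delta\Big\},\qquad 
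P=\{y\in\mathbb R^r:|\langle y,v\rangle|\le r\text{ for all }v\in T\}.$$
The set $T$ is compact, convex and contains $0$. By scaling, $y\in P$ exactly when $|F_y|\le\delta F_{\mathbf 1}$ on $X$. In particular, $P\supseteq[-\delta,\delta]^r$.

For each $\sigma\in\{\pm1\}^r$, let $y^\sigma$ maximize $\langle\sigma,y\rangle$ over $P\cap[-1,1]^r$. Put $J_\sigma=\{i:|y^\sigma_i|=1\}$. We claim that $|J_\sigma|>r/100$ for more than half of the vectors $\sigma$.

*The dual solutions.* Both $P$ and the cube contain $0$ in their interiors. So the normal cone of their intersection at $y^\sigma$ is the sum of their normal cones. We may therefore write $\sigma=u+u'$, where $u$ is an outer normal to $P$ at $y^\sigma$, and $u'$ is an outer normal to the cube there.

The vector $u'$ is supported on $J_\sigma$, and $\langle u',y^\sigma\rangle\ge0$. Hence
$$\sup_{y\in P}\langle u,y\rangle=\langle u,y^\sigma\rangle\le\langle\sigma,y^\sigma\rangle\le r.$$
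By the bipolar theorem, $u\in\operatorname{conv}(T\cup-T)\subseteq T-T$. Thus $\sigma$ agrees outside $J_\sigma$ with a point of $T-T$.

*A shattered set.* Suppose the claim fails. Apply Lemma 4(ii) to $T-T$, with $z=0$ and $h=1$. It gives a set $I$ with $|I|\ge r/5$ and $T_I-T_I\supseteq[-1,1]^I$. Lemma 5 then gives $S'\subseteq I$ with $|S'|>r/20$, and a point $b$ with
$$b+\big[-\tfrac1{400},\tfrac1{400}\big]^{S'}\subseteq T_{S'}.$$
All $b_i$ are positive, and their sum is at most $r/\delta$. So $S=\{i\in S':b_i\le40/\delta\}$ has at least $r/40$ elements.

The closure of $\mathcal M_S$ contains the box with center $b_S$ and relative half-width $\delta/16000$. A convex set and its closure have the same interior, so $S$ is $(\delta/20000)$-shattered. This contradicts the assumption on $\delta$ and proves the claim.

*The sparsifier.* Take $y=y^\sigma$ with $|J_\sigma|>r/100$. After replacing $y$ by $-y$ if necessary, more than $r/200$ of its entries equal $-1$. Then $\mathbf 1+y$ is the required sparsifier. ∎

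**Proof of part 2.** While the support size $r$ exceeds $40k$, apply Lemma 6 with
$$\delta=2\cdot10^4\beta(r/40)+\frac{\varepsilon}{10m}.$$
There are at most $m$ steps. Since $(199/200)^{139}<1/2$, for each $j\ge 0$ at most $139$ steps have $2^jk<r/40\le2^{j+1}k$. The errors therefore sum to at most
$$139\cdot2\cdot10^4\sum_{j\ge0}\beta(2^jk)+\frac\varepsilon{10}\le\frac\varepsilon2.$$
The final sum lies between $(1-\varepsilon/2)F_w$ and $e^{\varepsilon/2}F_w\le(1+\varepsilon)F_w$.

**Proof of part 1.** Let $S$ be $2\varepsilon$-shattered with center $b$. Put $w_i=1/b_i$ on $S$, and $w_i=0$ elsewhere. Let $w'$ be an $\varepsilon$-sparsifier of $w$, and let $R=\{i\in S:w'_i=0\}$. Taking nonnegative combinations of the sparsifier inequalities gives
$$|\langle w'-w,v\rangle|\le\varepsilon\langle w,v\rangle\qquad(v\in\mathcal M_S).$$
The two vectors $v^\pm_i=b_i(1\pm2\varepsilon\mathbf 1_{i\in R})$ lie in $\mathcal M_S$ and have the same inner product with $w'$. Hence
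$$(1-\varepsilon)(|S|+2\varepsilon|R|)\le(1+\varepsilon)(|S|-2\varepsilon|R|),$$
which simplifies to $|R|\le|S|/2$.

**Proof of part 3.** If $D(t)\le At^{-\alpha}$ for all $t$, then $\beta(k)\le(A/k)^{1/\alpha}$. Apply part 2 with
$$k=A\left(\frac{10^7}{(1-2^{-1/\alpha})\,\varepsilon}\right)^{\alpha}.$$
The converse follows from part 1, which gives $D(t)\le2\,\mathrm{sp}(t/2)$. ∎

## 4. Proof of Theorem 2

The case $d=0$ is trivial. By Theorem 1(3), it suffices to prove $D(t)=O(d/t^2)$.

Fix a $t$-shattered set $S$ of size $k\ge1$, with center $b$. For each $\sigma\in\{\pm1\}^S$, choose a finitely supported $\mu_\sigma\ge0$ on $X$ such that
$$\sum_x\mu_\sigma(x)f_i(x)=b_i(1+t\sigma_i)\qquad(i\in S).\tag{1}$$

For (a) and (b), we round these mixtures into a class of small VC dimension. We use Dudley's standard bound [V, §8.3]: if $\mathcal H\subseteq\{0,1\}^S$ has VC dimension at most $d\ge1$, and $\sigma$ is uniform, then
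$$\mathbb E\max_{h\in\mathcal H}\langle\sigma,h\rangle\le C\sqrt{dk}.$$

**Lemma 7.** *Let $\mathcal H$ be such a class. Suppose that for each $\sigma$ there is a random $h\in\mathcal H$ with $\mathbb Eh_i=\phi(\sigma_i)$ for all $i$, where $\phi(1)-\phi(-1)\ge\gamma>0$. Then $k=O(d/\gamma^2)$.*

*Proof.* Averaging over $\sigma$ and $h$ gives $\gamma k/2\le\mathbb E\langle\sigma,h\rangle\le C\sqrt{dk}$. ∎

### 4.1 Set systems

Given finitely many points $x$ with positive times $E_x$, define $h\in\{0,1\}^S$ by
$$h_i=1\iff\text{some }x\text{ has }f_i(x)=1\text{ and }E_x\le1/b_i.$$
Let $\mathcal H$ be the class of all vectors obtained in this way.

The VC dimension of $\mathcal H$ is at most the chain length. Indeed, suppose $\mathcal H$ takes every pattern on $i_1,\dots,i_\ell$, ordered so that $b_{i_1}\ge\dots\ge b_{i_\ell}$. The pattern equal to $1$ only at $i_a$ provides a point $x_a$ with $f_{i_a}(x_a)=1$ and $E_{x_a}\le1/b_{i_a}$. For $c>a$, this pattern has $h_{i_c}=0$ although $E_{x_a}\le1/b_{i_c}$. So $f_{i_c}(x_a)=0$, and we have a chain of length $\ell$.

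Given $\sigma$, take independent exponential times $E_x$ of rates $\mu_\sigma(x)$. By (1), the first time of a point with $f_i(x)=1$ is exponential of rate $b_i(1+t\sigma_i)$. Thus $\mathbb Eh_i=1-e^{-1-t\sigma_i}$, and Lemma 7 applies with $\gamma=2t/e$. This proves (a). ∎

### 4.2 Row sampling

Let $\xi$ be symmetric $p$-stable, so that $\mathbb Ee^{\mathrm iu\xi}=e^{-|u|^p}$. We first check that $\log|\xi|^p$ is tight, uniformly in $p\in(0,2]$.

Let $g$ be a standard Gaussian, let $u>0$, and put $\lambda=u^p$. Then $\mathbb Ee^{-u^2\xi^2/2}=\mathbb Ee^{-\lambda|g|^p}$. Since $\min(1,g^2)\le|g|^p\le1+g^2$, Markov's inequality gives
$$\Pr(|\xi|^p\le1/\lambda)\le e^{1/2}\,\mathbb Ee^{-\lambda\min(1,g^2)},\qquad
\Pr(|\xi|^p\ge1/\lambda)\le\frac{2\lambda}{1-e^{-1/2}}.$$
So there is an absolute constant $R$ such that $\log|\xi|^p\in[-R,R]$ with probability at least $1/2$.

Cover $[-R,R]$ by at most $(R+1)/t$ half-open intervals of length $2t$. Since $\log\frac{1+t}{1-t}\ge2t$, there is $\theta>0$ with
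$$\Pr\Big(\frac\theta{1+t}<|\xi|^p\le\frac\theta{1-t}\Big)\ge\frac t{2R+2}.\tag{2}$$

Let $\mathcal H$ consist of the vectors $h_i=\mathbf 1[\,|\langle a_i,z\rangle|^p>\theta b_i\,]$, for $z\in\mathbb R^n$. These are traces of unions of two halfspaces on the points $a_i/b_i^{1/p}$. Hence $\mathcal H$ has VC dimension $O(n)$.

Given $\sigma$, take $z=\sum_x\mu_\sigma(x)^{1/p}\xi_x\,x$, where the $\xi_x$ are independent copies of $\xi$. By stability and (1), $|\langle a_i,z\rangle|^p$ has the law of $b_i(1+t\sigma_i)|\xi|^p$. By (2), Lemma 7 applies with $\gamma=t/(2R+2)$. This proves (b). ∎

### 4.3 Seminorms

Rescale so that $b_i=1$. Only finitely many points occur in (1). Replace each $f_i$ by the maximum of the absolute values of supporting linear functionals, one at each of these points. This preserves (1), so $S$ remains $t$-shattered.

Now $f_i$ is the support function $h_{K_i}$ of a symmetric polytope $K_i$. Put $K=\sum_{i\in S}K_i$. By passing to its span, we may assume that $K$ has nonempty interior.

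For a full-dimensional polytope $Q$ and a nonempty compact convex set $L$, put
$$\partial(Q,L)=\sum_E\operatorname{vol}_{n-1}(E)\,h_L(u_E),$$
where $E$ ranges over the facets of $Q$, and $u_E$ is the outer unit normal. We use three standard facts about mixed volumes [Schn]:

- $\partial(Q,Q)=n\operatorname{vol}Q$.
- $\operatorname{vol}(Q+L)\ge\operatorname{vol}Q+\partial(Q,L)$.
- $\partial(Q,L)\ge n(\operatorname{vol}Q)^{1-1/n}(\operatorname{vol}L)^{1/n}$ (Minkowski's inequality).

Write $Q\ominus L=\{y:y+L\subseteq Q\}$. We claim that if $0\in L$, then for every polytope $Q$,
$$\operatorname{vol}(Q+L)+\operatorname{vol}(Q\ominus L)\ge2\operatorname{vol}Q.\tag{3}$$

This is trivial if $\operatorname{vol}Q=0$. Otherwise, fix for each facet $E$ a point $z_E\in L$ maximizing $\langle u_E,\cdot\rangle$. Given $y\in Q\setminus(Q\ominus L)$, let $s\in[0,1)$ be maximal with $y+sL\subseteq Q$. Some facet inequality is then tight, and for that facet $y+sz_E\in E$. So the prisms $E-[0,1]z_E$ cover $Q\setminus(Q\ominus L)$. Their volumes sum to $\partial(Q,L)$, and (3) follows from the second fact.

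Put $\tau_i=\partial(K,K_i)/(n\operatorname{vol}K)$. These numbers are nonnegative and sum to $1$. Thus $I=\{i:\tau_i\le2/k\}$ satisfies $|I|\ge k/2$ and $\sum_{i\in I}\tau_i^2\le2/k$.

Choose independent uniform signs $\sigma_i$ for $i\in I$, and put $\sigma_i=0$ otherwise. Let $\delta=t/8$. Start with the body $\delta K$ and go through $i\in I$ in order. Apply $+K_i$ if $\sigma_i=1$, and apply $\ominus K_i$ if $\sigma_i=-1$. Call the result $Q$. By (3),
$$\mathbb E\operatorname{vol}Q\ge\delta^n\operatorname{vol}K.\tag{4}$$

Suppose $Q\ne\emptyset$. Then $Q$ is symmetric. Since $h_{Q'\ominus L}\le h_{Q'}-h_L$ whenever $Q'\ominus L\neq\emptyset$, we have
$$0\le h_Q\le\sum_i(\delta+\sigma_i)f_i.\tag{5}$$
The vector $(1-t\sigma_i)_i$ belongs to $\mathcal M_S$, so (5) implies
$$0\le\sum_i(\delta+\sigma_i)(1-t\sigma_i)\le2\delta k+\sum_i\sigma_i-\frac{tk}2.$$
Thus $\sum_i\sigma_i\ge tk/4$. By Hoeffding's inequality, $\Pr(Q\ne\emptyset)\le e^{-t^2k/32}$.

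When $Q\ne\emptyset$, Minkowski's inequality and (5) also give
$$\Big(\frac{\operatorname{vol}Q}{\operatorname{vol}K}\Big)^{1/n}\le\frac{\partial(K,Q)}{n\operatorname{vol}K}\le\delta+\sum_i\sigma_i\tau_i\le\delta\exp\Big(\frac1\delta\sum_i\sigma_i\tau_i\Big).$$
Combining this with (4) and the Cauchy–Schwarz inequality,
$$1\le\Pr(Q\ne\emptyset)\cdot\mathbb E\exp\Big(\frac{2n}\delta\sum_i\sigma_i\tau_i\Big)\le\exp\Big(-\frac{t^2k}{32}+\frac{256n^2}{t^2k}\Big).$$
Therefore $k\le91n/t^2$. This proves (c). ∎

### 4.4 Cayley graphs

Let $\lambda$ be the left regular representation, so that $f_g(x)=\frac12\|x-\lambda(g)x\|^2$. Put $A_g=\frac12(\lambda(g)+\lambda(g^{-1}))$, a symmetric matrix of norm at most $1$. For $c\in\mathbb R^S$, define
$$Z(c)=\operatorname{tr}\exp\Big(\sum_{g\in S}c_gA_g\Big).$$
The function $Z$ is convex, and $Z(0)=|G|$. We need three further properties.

First, every $A_g$ fixes the constant vector, so
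$$\log Z(c)\ge\sum_gc_g.\tag{6}$$

Second, if $\sigma$ has independent uniform signs on $B\subseteq S$ and vanishes elsewhere, then
$$\mathbb EZ(c+\theta\sigma)\le e^{\theta^2|B|/2}Z(c).\tag{7}$$
This is the Ahlswede–Winter argument. For one sign and any symmetric $H$, the Golden–Thompson inequality gives
$$\mathbb E\operatorname{tr}e^{H\pm\theta A_g}\le\operatorname{tr}\big(e^H\cosh(\theta A_g)\big)\le e^{\theta^2/2}\operatorname{tr}e^H.$$
Apply this to one sign at a time.

Third, with products and exponentials taken coordinatewise,
$$Z(ce^{-v})\le Z(c)\qquad(v\in\mathcal M_S).\tag{8}$$
To see this, write $v_g=\frac12\|z-\pi(g)z\|^2$, where $\pi$ is a finite direct sum of copies of $\lambda$. Following Schoenberg's Gaussian construction, take a standard Gaussian vector $\Gamma$. Let $U$ be the diagonal unitary matrix with entries
$$U_{uu}=\exp\big(\mathrm i\langle\Gamma,\pi(u^{-1})z\rangle\big),\qquad u\in G.$$
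If $u=gu'$, then $\|\pi(u^{-1})z-\pi(u'^{-1})z\|^2=2v_g$. It follows that $\mathbb E\,UA_gU^*=e^{-v_g}A_g$. Since $\operatorname{tr}\exp$ is convex and unitarily invariant on Hermitian matrices, Jensen's inequality gives (8).

We now build a vector $c$ with large coordinates and small $Z(c)$. Put $\theta=t/10$ and
$$S_j=\{g\in S:2^{j-1}<b_g\le2^j\}.$$
Start with $c=0$, and process the nonempty classes in increasing order of $j$. At stage $j$, let $\sigma$ have independent uniform signs on $S_j$ and vanish elsewhere. By shattering, the vector $v^\sigma_g=2^{-j}b_g(1-t\sigma_g)$ belongs to $\mathcal M_S$. Replace $c$ by
$$c'=\mathbb E\big[(c+\theta\sigma)e^{-v^\sigma}\big].$$
Convexity, (8) and (7) give $Z(c')\le e^{\theta^2|S_j|/2}Z(c)$.

Consider $g\in S_j$, and put $a=2^{-j}b_g\in(\frac12,1]$. The coordinate $c_g$ is zero before stage $j$. At stage $j$ it becomes
$$\theta e^{-a}\sinh(at)\ge\theta t\,ae^{-a}\ge0.3\,\theta t.$$
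A later stage $l$ multiplies it by $\exp(-2^{-l}b_g)\ge\exp(-2^{j-l})$. These factors have product at least $1/e$.

At the end, therefore, every coordinate is at least $\theta t/10$. By (6),
$$\frac{\theta tk}{10}\le\log Z(c)\le\log|G|+\frac{\theta^2k}2.$$
Hence $k\le200\log|G|/t^2$. This proves (d). ∎

## 5. Proof of Theorem 3

The instance consists of many nearly orthogonal stars, as in Alon–Boppana type bounds. Put
$$q=\Big\lfloor\frac1{64\varepsilon^2}\Big\rfloor,\qquad\gamma=\frac{(8p)^{-p}}{800},\qquad J=1+\lfloor\gamma n^{p/2}\rfloor.$$
The assumptions give $11\le q\le n-1$.

For $j\in[J]$, choose independent uniformly random orthonormal systems $(u_j,e_{j1},\dots,e_{jq})$ in $\mathbb R^n$. The rows are $a_{ji}=u_j+e_{ji}$. For independent uniform signs $\sigma_{ji}$, define the test vectors
$$x_j=u_j+q^{-1/2}\sum_{i=1}^q\sigma_{ji}e_{ji}.$$
The cone $\mathcal M$ contains the vector $v$ with entries
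$$v_{ji}=\sum_{l=1}^J|\langle a_{ji},x_l\rangle|^p=(1+\sigma_{ji}q^{-1/2})^p+R_{ji},$$
where $R_{ji}$ is the sum over $l\ne j$.

Condition on the signs and on the $j$th system. The other $x_l$ are then independent and uniform on the sphere of radius $\sqrt2$. So $R_{ji}$ is a sum of $J-1$ independent copies of $|2\omega_1|^p$, where $\omega$ is uniform on the unit sphere.

For $s\ge2$, comparison with a Gaussian vector gives $\mathbb E|\omega_1|^s\le(s/n)^{s/2}$. Hence all the $R_{ji}$ have the same mean $\kappa\le\gamma(4p)^{p/2}\le1$, and
$$\operatorname{Var}R_{ji}\le\gamma n^{p/2}\Big(\frac{8p}n\Big)^p\le\frac1{800q}.$$

Put $h=1/(2\sqrt q)$, and call $(j,i)$ *bad* if $|R_{ji}-\kappa|>h$. By Chebyshev's inequality, each index is bad with probability at most $1/200$. Fix the orthonormal systems so that the expected fraction of bad indices, over $\sigma$, is at most $1/200$. Then at least half of all sign vectors have at most $Jq/100$ bad indices.

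For $0\le s\le1$, we have $(1+s)^p\ge1+s$ and $(1-s)^p\le1-s$. So every index that is not bad satisfies
$$\sigma_{ji}(v_{ji}-1-\kappa)\ge h.$$
By Lemma 4(ii), there is a set $S$ with $|S|\ge Jq/5$ such that $\mathcal M_S$ contains $(1+\kappa)\mathbf 1+[-h,h]^S$. Since $h/(1+\kappa)\ge1/(4\sqrt q)\ge2\varepsilon$, the set $S$ is $2\varepsilon$-shattered, with all $b_i$ equal.

The proof of Theorem 1(1) now shows that every $\varepsilon$-sparsifier of the unweighted sum over $S$ has at least $Jq/10\ge c_pn^{p/2}/\varepsilon^2$ terms. ∎

## 6. Remarks

Lemma 6 succeeds for a random $\sigma$ with probability at least $1/2$. The sparsifiers of Theorem 2 are therefore found by solving an expected $O(\log m)$ convex programs. These are linear programs when $X$ is finite, and semidefinite programs for Cayley graphs. We do not obtain polynomial-time algorithms for general norms or for hypergraph cuts.

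We leave two size questions open. One is whether $O_p(n^{p/2}/\varepsilon^2)$ rows suffice for every $p>2$. The other is whether spectral hypergraph sparsifiers need only $O(n/\varepsilon^2)$ hyperedges; the known bound is $O(n\log n/\varepsilon^2)$ [LZ]. By Theorem 1, each is equivalent to the corresponding bound on $D(t)$.
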